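# On an analogue of Warren's inequality over local fields and the number of sign conditions on arbitrary sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a local field of any characteristic and $\Lambda\subset K^*$ an open subgroup of finite index. The $\Lambda$-sign of an element of $K$ is its class in $\{0\}\cup K^*/\Lambda$. We prove that $s$ polynomials of degree at most $d$ in $k$ variables realize at most
$$C^k\deg(V)\,(sd)^{\dim V}$$
$\Lambda$-sign conditions on the $K$-points of a variety $V$, where $C$ depends only on $K$ and $\Lambda$. This carries Warren's inequality, and its Bezout-type refinements, from the real numbers to power residues over the $p$-adic numbers, with the optimal exponents of $s$ and $d$.

Over a real closed field we show that the number of sign conditions on an *arbitrary* set $X\subset\mathrm R^k$ is at most $12^kH_X(sd)$, where $H_X$ is the Hilbert function of $X$. We also give a version for arbitrary functions. The proofs use neither Morse theory nor cohomology.

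## 1. Introduction

### 1.1. History and motivation

Many applications of real algebraic geometry to combinatorics and complexity theory rest on one fact: a family of polynomials realizes few sign conditions. Over $\mathbb Q_p$ the role of signs is played by power residues, which generate all definable sets by Macintyre's theorem [13]. The following notation covers both cases.

**Notation 1.1.** Let $K$ be a local field and $\Lambda\subset K^*$ an open subgroup of finite index. Put $\operatorname{sign}_\Lambda(0)=0$, and $\operatorname{sign}_\Lambda(c)=c\Lambda$ for $c\ne0$. For a tuple $\mathcal F=(f_1,\dots,f_s)$ of $K$-valued functions on a set $X$, let $N_\Lambda(\mathcal F,X)$ be the number of distinct vectors
$$(\operatorname{sign}_\Lambda f_1(x),\dots,\operatorname{sign}_\Lambda f_s(x)),\qquad x\in X.$$
These vectors are the *sign conditions* realized on $X$. For the usual signs in a real closed field $\mathrm R$ we write $N(\mathcal F,X)$.

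The basic examples are $\mathbb R_{>0}\subset\mathbb R^*$, the $n$-th powers in $\mathbb Q_p^*$, and the elements of $\mathbb F_q((t))^*$ whose valuation is divisible by $n$.

**Notation 1.2.** For an algebraic set $V\subset\overline K{}^k$ let $V(K)=V\cap K^k$ and
$$\delta_V(t)=\sum_Y\deg(Y)\,t^{\dim Y},$$
where $Y$ runs over the irreducible components of $V$. For any $X\subset K^k$, let $H_X(t)$ be the dimension of the space of functions on $X$ given by polynomials of degree at most $t$.

The classical bound is the following.

**Theorem A** (Warren [19], Pollack and Roy [15]). *If $\mathcal P$ consists of $s\ge k$ real polynomials of degree at most $d$, then $N(\mathcal P,\mathbb R^k)\le(O(sd/k))^k$.*

Polynomial partitioning calls for bounds on a variety in which the degrees of its equations are kept apart from $d$. Barone and Basu proved such a bound.

**Theorem B** (Barone and Basu [2]). *Let $\ell\le k$ and $\deg Q_i\le d_i$. Suppose that the real zero set $V_i$ of $Q_1,\dots,Q_i$ has real dimension at most $k_i$, and put $k_0=k$. Assume $2\le d_1\le d_2$, $(k+1)d_i\le d_{i+1}$ for $2\le i<\ell$, and $(k+1)d_\ell\le d$. Then the realizations on $V_\ell$ of the sign conditions of $s$ polynomials of degree at most $d$ have altogether at most*
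$$O(k)^{2k}(sd)^{k_\ell}\prod_{i=1}^\ell d_i^{\,k_{i-1}-k_i}$$
*connected components.*

Walsh [18] later showed that an irreducible variety $V$ meets at most $C(k)\deg(V)\deg(P)^{\dim V}$ connected components of the real set $\{P\neq0\}$. Basu and Parida [4] gave bounds that do not involve $k$, at the price of a higher power of $\deg V$. In all of these results sign conditions are counted through connected components.

Over a non-archimedean local field there are no components to count. For algebraically closed valued fields, Basu and Patel [5] restored the topology by using Berkovich spaces, and obtained the optimal exponent of $s$. Their results do not concern power residues of rational points. For $\mathbb Q_p$, the model-theoretic method of Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko [1] gives the exponent $2k-1$ for $s$, with no control of the dependence on $d$. We are not aware of a published analogue of Theorem A over $\mathbb Q_p$.

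One case has long had an algebraic treatment. Rónyai, Babai and Ganapathy [17] observed that, over any field, the number of *zero patterns* of $f_1,\dots,f_s$ is at most the dimension of the span of the products $\prod_{i\in I}f_i$. We show that a dimension count also controls signs.

### 1.2. Failure of the naive dimension count

The inequality of [17] does not hold for signs.

**Example 1.3.** The points $(2,3)$, $(\frac12,-3)$, $(-\frac12,-\frac13)$ and $(-3,\frac12)$ lie in four different quadrants. They all satisfy $xy-x-y-1=0$, so on them the functions $1,x,y,xy$ span a space of dimension only three.

Moreover, no argument valid over all fields can succeed. By Weil's character sum estimates, $X-1,\dots,X-s$ realize all $2^s$ patterns of quadratic residues modulo every large prime. The absolute value of $K$ will therefore have to enter, and the constants must depend on the residue field.

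### 1.3. Main results

Throughout, $k\ge1$, $\mathcal P=(P_1,\dots,P_s)$ is a tuple of polynomials in $k$ variables over the ground field, and $D$ is a positive integer with $\sum_i\deg P_i\le D$. If all the degrees are at most $d$, one may take $D=sd$.

**Theorem 1.** *Let $K$ be a local field and $\Lambda\subset K^*$ an open subgroup of finite index. There is a constant $C=C(K,\Lambda)$ such that for all $k$, all $\mathcal P$ and all algebraic sets $V\subset\overline K{}^k$,*
$$N_\Lambda(\mathcal P,V(K))\le C^k\,\delta_V(D).$$
*In particular, $N_\Lambda(\mathcal P,K^k)\le(Csd)^k$.*

The index of $\Lambda$ may be divisible by the residue characteristic. The set $V$ may be singular, and $V(K)$ need not be Zariski dense in it.

Theorem 1 yields a bound with the shape of Theorem B, with no gaps required between the degrees.

**Corollary 2.** *Let $1\le d_1\le\dots\le d_\ell\le D$, and let $\mathcal Q_i$ be a finite set of polynomials of degree at most $d_i$. Suppose that the zero set $V_i\subset\overline K{}^k$ of $\mathcal Q_1\cup\dots\cup\mathcal Q_i$ has dimension at most $k_i$, and put $k_0=k$. Then*
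$$N_\Lambda(\mathcal P,V_\ell(K))\le C^kD^{k_\ell}\prod_{i=1}^\ell d_i^{\,k_{i-1}-k_i}.$$

The next example shows that none of the exponents can be lowered.

**Example 1.4.** Let $c\in K^*\setminus\Lambda$, $k=k_0\ge\dots\ge k_\ell$ and $d\ge d_\ell$. Fix distinct $a_1,\dots,a_d\in K$. Let $\mathcal Q_i$ consist of the polynomials $\prod_{n\le d_i}(X_j-a_n)$ for $k_i<j\le k_{i-1}$.

By interpolation, choose $\lceil\log_2d\rceil$ univariate polynomials of degree less than $d$ whose values at $a_n$ lie in $\{1,c\}$ and spell the binary digits of $n-1$. Put these in $\mathcal P$, in each of the $k$ variables. Take an integer $u\ge\max(1,\log_2d)$ and distinct small $\eta_1,\dots,\eta_u\in K$. Add to $\mathcal P$ the polynomials $\prod_{n\le d}(X_j-a_n-\eta_l)$ for $j\le k_\ell$ and $l\le u$.

Then $s\le2ku$. The points of $V_\ell$ whose first $k_\ell$ coordinates have the form $a_n+\eta_l$ realize distinct sign conditions, and there are $(ud)^{k_\ell}\prod d_i^{k_{i-1}-k_i}$ of them. So Corollary 2 is sharp up to the factor $(2Ck)^k$.

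Over a real closed field the variety can be dispensed with, and so can the polynomials.

**Theorem 3.** *Let $\mathrm R$ be a real closed field.*

*(a) For every set $X\subset\mathrm R^k$,*
$$N(\mathcal P,X)\le12^kH_X(D).$$

*(b) Let $\mathcal F=(f_1,\dots,f_s)$ be arbitrary $\mathrm R$-valued functions on a non-empty set $X$. Let $h(n)$ be the dimension of the span of the functions $f_1^{\alpha_1}\cdots f_s^{\alpha_s}$ with $0\le\alpha_i\le n$. If $n$ is a power of two, then*
$$N(\mathcal F,X)^{1-1/n}\le h(n).$$
*In particular, $N(\mathcal F,X)\le2h(4s)$.*

For $X=\mathrm R^k$, part (a) gives $12^k\binom{sd+k}{k}$, which is Theorem A.

The two consequences below are of the kind for which Warren's inequality is usually invoked. The real case of the first is due to Goldberg and Jerrum [10].

**Corollary 4.** *(a) Let $(A_x)_{x\in K^k}$ be a family of subsets of a set $Z$. Suppose that for each $z\in Z$, the $\Lambda$-signs at $x$ of some $s$ polynomials of degree at most $d$ decide whether $z\in A_x$. Then the family has Vapnik–Chervonenkis dimension at most $2k\log_2(2Cksd)$.*

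*(b) Let $K$ be a finite extension of $\mathbb Q_p$, and let $A\subset K^r$ be definable in the language of fields. There is a constant $C_A$ with the following property. For all $k$ and all polynomial maps $F_1,\dots,F_s\colon K^k\to K^r$ of degree at most $d$, there are at most $(C_Asd)^k$ sets of the form $\{i:F_i(x)\in A\}$ with $x\in K^k$.*

**Remark 1.5.** Our method counts sign conditions and not connected components, and the dimensions in Corollary 2 are taken over $\overline K$. So it does not reprove Theorem B in full. Also, for non-archimedean $K$ we do not know whether $(Csd)^k$ can be improved to $(Csd/k)^k$ when $s\ge k$.

### 1.4. Outline of the proofs of the main theorems

We first remove the zeros and pick one point from each sign condition. This gives a finite set $S$ on which the functions $f_i$ do not vanish. Let $m$ be the exponent of $K^*/\Lambda$, and write $f^\varepsilon=\prod f_i^{\varepsilon_i}$ for $\varepsilon\in\{0,\dots,m-1\}^s$.

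Multiplying $f^\varepsilon$ by a non-zero $m$-th power does not change its sign. We therefore take two spaces $U$ and $W$ of functions on $S$ with
$$f^\varepsilon g^m\in W\qquad\text{for all }\varepsilon\text{ and all }g\in U.$$
For polynomials one can arrange that $\dim W/\dim U\le(2m)^k$, whatever $s$ and $d$ are.

The sizes $|f_i(a)|$ are uncontrolled. We compensate with a single weight on $S$, chosen to balance $W$. Since $U$ is almost as large as $W$, this one weight works for every $\varepsilon$ at once.

Over $\mathbb R$ the weight is the isotropic position of Barthe [3] and Forster [7]. When $U$ consists of the constants, our argument is Forster's lower bound for sign-rank, and gives $|S|\le(\dim W)^2$. The new step is to test against the Christoffel–Darboux kernel of $U$. This divides the bound by $\dim U$ and produces the correct exponent.

Over a non-archimedean field there is no positivity, and the weight comes from linear programming. We show that for every $\varepsilon$, a fixed proportion of the points of $S$ are peaks of functions $f^\varepsilon g^m$. The peaks then determine the sign condition, up to a bounded ambiguity. We count the possible peak patterns by reducing a variety modulo the maximal ideal.

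Section 2 collects the tools, and Section 3 contains the proofs.

## 2. Preliminary results

### 2.1. Ranks and Hilbert functions

**Notation 2.1.** Let $S$ be a finite set and $W\subset K^S$ a subspace of dimension $w$ that contains the constants. For $T\subset S$ put $\operatorname{rk}_W(T)=\dim W|_T$.

A *$W$-basis* is a set $B\subset S$ for which the restriction $W\to K^B$ is bijective. Its *Lagrange functions* $\ell_b\in W$, for $b\in B$, equal $1$ at $b$ and vanish on $B\setminus\{b\}$.

We fix a linear basis of $W$, write $u_a\in K^w$ for its vector of values at $a$, and put $\det_B=\det(u_b)_{b\in B}$, up to sign. For $y\colon S\to\mathbb R$ we write $y(T)=\sum_{a\in T}y_a$.

Every $W$-basis satisfies $|B\cap T|\le\operatorname{rk}_W(T)$. Given a chain of subsets $T$, extending bases step by step gives a $W$-basis with equality along the whole chain. We call such a basis *greedy* for the chain.

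**Lemma 2.2.** *For $X\subset K^k$ and positive integers $M$ and $t$, we have $H_X(Mt)\le M^kH_X(t)$.*

*Proof.* Fix a monomial order that refines the degree. Then $H_X(t)$ counts the monomials of degree at most $t$ that are not leading monomials of the ideal of $X$. This set of monomials is closed under division. The map $\alpha\mapsto(\lfloor\alpha_i/M\rfloor)_i$ on exponents sends those of degree at most $Mt$ to those of degree at most $t$, and it is at most $M^k$-to-one. ∎

### 2.2. Removing the zeros

The first lemma is the triangularity argument of [17], applied to blocks.

**Lemma 2.3.** *Let $f_1,\dots,f_s$ be functions on $X$. For $I\subset\{1,\dots,s\}$, put $f_I=\prod_{i\in I}f_i$, and let $X_I$ be the set on which exactly the $f_i$ with $i\in I$ are non-zero. For any finite-dimensional spaces $W_I$ of functions on $X$,*
$$\sum_I\dim W_I|_{X_I}\le\dim\sum_If_IW_I.$$

*Proof.* Choose $g_{I,j}\in W_I$ whose restrictions form a basis of $W_I|_{X_I}$. Suppose that the functions $f_Ig_{I,j}$ satisfy a non-trivial linear relation, and let $I$ be minimal among the index sets that occur in it. On $X_I$ we have $f_J=0$ unless $J\subset I$, and $f_I$ has no zeros. So the relation restricts to a non-trivial relation among the $g_{I,j}|_{X_I}$, a contradiction. ∎

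We use Bezout's inequality in the following form [9, §8.4]. If $Y$ is irreducible and $Q$ does not vanish identically on $Y$, then the components of $Y\cap\{Q=0\}$ have dimension $\dim Y-1$, and their degrees sum to at most $\deg Y\deg Q$.

**Lemma 2.4.** *There is a finite family $\mathcal Y$ of irreducible varieties with*
$$\sum_{Y\in\mathcal Y}\delta_Y(D)\le(k+1)\,\delta_V(D)$$
*such that every $x\in V$ lies on some $Y\in\mathcal Y$ with this property: each $P_i$ that vanishes at $x$ vanishes identically on $Y$.*

*Proof.* Let $\mathcal Y_0$ be the set of components of $V$. Let $\mathcal Y_{j+1}$ consist of the components of the sets $Y\cap\{P_i=0\}$, where $Y\in\mathcal Y_j$ and $P_i$ does not vanish identically on $Y$.

Since $\sum\deg P_i\le D$, Bezout's inequality shows that $\sum_{Y\in\mathcal Y_j}\delta_Y(D)$ does not increase with $j$. Also $\mathcal Y_{k+1}=\emptyset$. Take $\mathcal Y=\bigcup_j\mathcal Y_j$. Given $x$, choose a member of $\mathcal Y$ of least dimension containing $x$. ∎

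### 2.3. Balanced weights over the reals

The next lemma is due to Barthe [3] and, for vectors in general position, to Forster [7]. We include the short proof.

**Lemma 2.5.** *Let $W\subset\mathbb R^S$ and $N=|S|$. Suppose that $\operatorname{rk}_W(T)>w|T|/N$ for every non-empty proper subset $T\subset S$. Then there is a function $\omega\colon S\to\mathbb R_{>0}$ such that the orthogonal projection $\Pi$ of $\mathbb R^S$ onto $\omega W$ has all its diagonal entries equal to $w/N$.*

*Proof.* For $y\in\mathbb R^S$ put
$$G(y)=\sum_ae^{y_a}u_au_a^{\mathsf T},\qquad\Phi(y)=\log\det G(y)-\frac wN\,y(S).$$
Adding a constant to $y$ does not change $\Phi$.

Number $S$ so that $y_1\ge\dots\ge y_N$, and let $B$ be greedy for the chain $T_j=\{1,\dots,j\}$. Summation by parts gives
$$y(B)-\frac wN\,y(S)=\sum_{j<N}(y_j-y_{j+1})\Bigl(\operatorname{rk}_W(T_j)-\frac{jw}N\Bigr)\ge\frac{y_1-y_N}{N}.$$
By the Cauchy–Binet formula, $\det G(y)\ge e^{y(B)}\det_B^2$. Hence $\Phi(y)\ge\text{const}+(\max y-\min y)/N$, and $\Phi$ attains its minimum.

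At the minimum, $e^{y_a}u_a^{\mathsf T}G^{-1}u_a=w/N$ for all $a$. With $\omega_a=e^{y_a/2}$ we have $\Pi_{ab}=\omega_a\omega_b\,u_a^{\mathsf T}G^{-1}u_b$, which proves the lemma. ∎

### 2.4. Peaks over non-archimedean fields

In this subsection $K$ is non-archimedean. It has valuation ring $\mathcal O$, uniformizer $\pi$ and residue field $\mathbb F_q$, and $|\pi|=1/q$.

**Definition 2.6.** A *weight* on a finite set $S$ is a map $\omega\colon S\to q^{\mathbb Q}$. For $v\in K^S$ put $\|v\|=\max_a\omega_a|v(a)|$. A non-zero function $v$ *peaks* at $a$ if $\omega_a|v(a)|=\|v\|$. A $W$-basis is *$\omega$-maximal* if it maximizes $|\det_B|\prod_{b\in B}\omega_b$ among all $W$-bases.

Maximal bases are the weighted Fekete sets of approximation theory, and they have the usual property.

**Lemma 2.7.** *Let $B$ be an $\omega$-maximal $W$-basis. Then each $\ell_b$ peaks at $b$, and every non-zero $v\in W$ peaks at some point of $B$.*

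*Proof.* By Cramer's rule, $\ell_b(a)$ is the factor by which $\det_B$ changes when $u_b$ is replaced by $u_a$. Maximality gives $\omega_a|\ell_b(a)|\le\omega_b$, which is the first assertion. The second follows from $v=\sum_bv(b)\ell_b$ and the ultrametric inequality. ∎

The following form converts a congruence into a statement about peaks.

**Lemma 2.8.** *Let $e\ge1$ and $r=q^e+q^{e-1}-1$. There is a binary form $\Theta$ over $K$ of degree $r$ such that for all $(x,y)\in K^2\setminus\{0\}$,*
$$|\Theta(x,y)|\le\max(|x|,|y|)^r,$$
*with equality exactly when $y\ne0$ and $x/y\in1+\pi^e\mathcal O$.*

*Proof.* Represent the points of $\mathbb P^1(K)$ by vectors $z$ whose largest coordinate has absolute value $1$. Then $|\det(z,z')|$ is an ultrametric, and $\mathrm{GL}_2(\mathcal O)$ acts transitively by isometries.

There are $r+1$ closed balls of radius $q^{-e}$. Choose points $z_0=(1,1),z_1,\dots,z_r$, one in each ball. The distance between points of two different balls depends only on the balls. By transitivity, the product $\prod_{j\ne i}|\det(z_i,z_j)|$ is therefore independent of $i$. Put
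$$\Theta(z)=\prod_{j=1}^r\frac{\det(z,z_j)}{\det(z_0,z_j)}.$$
On the ball of $z_0$ we have $|\Theta|=1$. On the ball of $z_i$ with $i\ge1$, we have
$$|\Theta(z)|=\frac{|\det(z,z_i)|}{|\det(z_i,z_0)|}<1.$$
The ball of $z_0$ is given by the condition $x/y\in1+\pi^e\mathcal O$. ∎

The last lemma is a count by reduction, in the spirit of Oesterlé [14]. What matters is that the bound does not depend on the size of $\mathcal G$.

**Lemma 2.9.** *Let $Y\subset\overline K{}^k$ be irreducible, $S\subset Y(K)$ finite, and $\omega$ a weight on $S$. Let $\mathcal G$ be a finite non-empty set of polynomials over $K$ of degree at most $t$, where $t\ge1$, none of which vanishes on all of $S$. Let $\mathcal G(a)$ be the set of $g\in\mathcal G$ that peak at $a$. Then the number of distinct non-empty sets $\mathcal G(a)$ is at most*
$$\deg(Y)\,\bigl((q+1)t\bigr)^{\dim Y}.$$

*Proof.* Choose $n$ with $\omega(S)\subset q^{\mathbb Z/n}$. The field $K'=K(\pi^{1/n})$ still has residue field $\mathbb F_q$. Multiply each $g\in\mathcal G$ by a constant in $K'$ so that $\|g\|=1$.

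These polynomials define a rational map $\varphi$ from $Y$ to a projective space $\mathbb P$. Let $Z$ be the closure of its image, and put $j=\dim Z\le\dim Y$. The pullback of $j$ general hyperplanes has at least $\deg Z$ irreducible components. Bezout's inequality gives $\deg Z\le\deg(Y)\,t^j$.

Suppose $\mathcal G(a)\ne\emptyset$. Then $\max_g|g(a)|=1/\omega_a$, and this maximum is attained exactly on $\mathcal G(a)$. So the reduction of $\varphi(a)$ is a point of $\mathbb P(\mathbb F_q)$ whose non-zero coordinates are indexed by $\mathcal G(a)$. It suffices to count these reductions.

Let $L$ be a finite extension of $K'$ over which $Z$ is defined. The closure of $Z$ in $\mathbb P_{\mathcal O_L}$ is integral and flat over $\mathcal O_L$. Its special fibre therefore has pure dimension $j$ and degree $\deg Z$ (see [11, §III.9] or [9, §20.3]). This fibre contains all our reductions.

Finally, an irreducible projective variety $Z'$ over $\overline{\mathbb F}_q$ contains at most $\deg(Z')(q+1)^{\dim Z'}$ points of $\mathbb P(\mathbb F_q)$. Indeed, the finite set $\mathbb P(\mathbb F_q)$ is cut out by the forms $x_i^qx_l-x_ix_l^q$. If $\dim Z'>0$, one of these does not vanish identically on $Z'$, and the claim follows by Bezout's inequality and induction. Summing over the components of the special fibre proves the lemma. ∎

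## 3. Proofs of the main theorems

We treat real closed fields in §3.1. The non-archimedean weight is constructed in §3.2 and used in §3.3. The corollaries are deduced in §3.4.

### 3.1. Proof of Theorem 3

For $W$ as in Notation 2.1, put
$$\rho(W)=\max_{\emptyset\ne T\subset S}\frac{|T|}{\operatorname{rk}_W(T)}.$$

**Proposition 3.1.** *Let $f_1,\dots,f_s$ be nowhere vanishing $\mathrm R$-valued functions on a finite non-empty set $S$, with different sign vectors at different points. Let $U,W\subset\mathrm R^S$ be subspaces such that $1\in U$, and $f^\varepsilon g^2\in W$ for all $\varepsilon\in\{0,1\}^s$ and $g\in U$. Then there is a non-empty $T\subset S$ with*
$$\rho(W)=\frac{|T|}{\operatorname{rk}_W(T)}\le\frac{\operatorname{rk}_W(T)}{\operatorname{rk}_U(T)}.$$
*In particular, $\rho(W)^2\le\rho(U)$.*

*Proof.* For fixed $|S|$ and $s$ this is a first-order statement. By the Tarski–Seidenberg principle we may assume $\mathrm R=\mathbb R$.

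Let $T$ be minimal under inclusion among the sets that attain $\rho(W)$, and restrict all functions to $T$. Put $N=|T|$, $w=\operatorname{rk}_W(T)$ and $h=\operatorname{rk}_U(T)$. We must show that $Nh\le w^2$.

By the minimality of $T$, Lemma 2.5 applies and gives $\omega$ and $\Pi$. Since $\Pi$ is positive semidefinite, $|\Pi_{ab}|\le w/N$ for all $a,b$. Hence
$$\|v\|_\infty\le\frac wN\,\|v\|_1\qquad\text{for all }v\in\omega W.\tag{1}$$

Fix $\varepsilon$, and let $\chi_\varepsilon\in\{\pm1\}^T$ be the vector of signs of $f^\varepsilon$. Give $U$ the inner product $\sum_a\omega_a|f^\varepsilon(a)|\,g(a)g'(a)$, and choose an orthonormal basis $g_1,\dots,g_h$. Put
$$v=\omega f^\varepsilon\sum_{j=1}^hg_j^2\in\omega W.$$
Then $\langle\chi_\varepsilon,v\rangle=\|v\|_1=h$.

The value $\sum_jg_j(a)^2$ is the maximum of $g(a)^2$ over the unit vectors $g\in U$. For each unit vector $g$, the function $\omega f^\varepsilon g^2$ lies in $\omega W$ and has $\ell^1$-norm $1$. Applying (1) to these functions gives $\|v\|_\infty\le w/N$. It follows that $\|v\|_2^2\le hw/N$, and so
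$$h^2=\langle\Pi\chi_\varepsilon,v\rangle^2\le\|\Pi\chi_\varepsilon\|_2^2\,\frac{hw}N.$$
Thus $\|\Pi\chi_\varepsilon\|_2^2\ge Nh/w$ for every $\varepsilon$.

Now average over $\varepsilon$. The mean of $\chi_\varepsilon(a)\chi_\varepsilon(b)$ is
$$\prod_i\tfrac12\bigl(1+\operatorname{sign}(f_i(a)f_i(b))\bigr),$$
which is $1$ if $a=b$ and $0$ otherwise. So the mean of $\|\Pi\chi_\varepsilon\|_2^2$ is $\operatorname{tr}\Pi=w$. This gives $Nh\le w^2$.

Finally, $\rho(W)^2=N^2/w^2\le N/h\le\rho(U)$. ∎

*Proof of Theorem 3.* Define the sets $X_I$ as in Lemma 2.3. For each non-empty $X_I$, let $S_I\subset X_I$ contain one point for each sign condition realized on $X_I$. The number to be bounded is $N=\sum_I|S_I|$. We apply Proposition 3.1 on $S_I$, to the functions indexed by $I$.

(a) Let $U$ and $W$ be given by the polynomials of degree at most $D$ and $3D$, respectively. Proposition 3.1 and Lemma 2.2 give $\rho(W)\le3^k$, so $|S_I|\le3^kH_{X_I}(3D)$. By Lemmas 2.3 and 2.2,
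$$N\le3^kH_X(4D)\le12^kH_X(D).$$

(b) Let $W_j$ be spanned by the monomials in the $f_i$, $i\in I$, with all exponents less than $2^j$. On $S_I$ we have $\rho(W_0)=|S_I|\le N$. Proposition 3.1 gives $\rho(W_{j+1})^2\le\rho(W_j)$. For $n=2^j$ it follows that
$$|S_I|\le N^{1/n}\dim W_j|_{X_I}.$$
Summing over $I$ and using Lemma 2.3 gives $N\le N^{1/n}h(n)$.

For the last assertion, take a power of two $n$ with $2s\le n\le4s$. Then $N^{1/n}\le3^{1/2}<2$. ∎

### 3.2. A weight with many peaks

Let $K$ be non-archimedean. The following proposition takes the place of Proposition 3.1.

**Proposition 3.2.** *Let $f_1,\dots,f_s\colon S\to K^*$ be functions on a finite non-empty set $S$, and let $m\ge1$. Let $U,W\subset K^S$ be subspaces such that $1\in U$, and $f^\varepsilon g^m\in W$ for all $\varepsilon\in\{0,\dots,m-1\}^s$ and $g\in U$. Suppose that*
$$\operatorname{rk}_W(T)\le R\operatorname{rk}_U(T)\qquad\text{for all }T\subset S.$$
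*Then there is a weight $\omega$ on $S$ such that, for every $\varepsilon$, the set*
$$E_\varepsilon=\{a\in S: f^\varepsilon g^m\text{ peaks at }a\text{ for some non-zero }g\in U\}$$
*has at least $|S|/R$ elements.*

*Proof.* **Step 1: a fractional basis.** Let $\mu\in\mathbb R^S$ be the point of least Euclidean norm in the convex hull of the indicator vectors $1_B$ of the $W$-bases. This is Fujishige's minimum-norm base [8]. It is rational, because it is the projection of the origin onto a rational affine subspace. For $\tau\ge0$ put $T_\tau=\{a:\mu_a\le\tau\}$.

For any set $B$ we have
$$\mu(B)=\int_0^\infty\bigl(|B|-|B\cap T_\tau|\bigr)\,d\tau.$$
So a $W$-basis, or a $U$-basis, minimizes $\mu(B)$ exactly when it is greedy for the chain $(T_\tau)$.

Consider the representations $\mu=\sum_Bp_B1_B$ with $p_B\ge0$, where $B$ runs over the $W$-bases. Each has $\sum p_B=1$, since all $W$-bases have the same size. Choose one that maximizes $\sum p_B\log_q|\det_B|$, and call $B$ *active* if $p_B>0$.

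Since $\mu$ has least norm, $\mu(B)\ge\langle\mu,\mu\rangle$ for every $W$-basis $B$. Also $\sum p_B\,\mu(B)=\langle\mu,\mu\rangle$. Hence the active bases minimize $\mu(B)$, and so they are greedy. Averaging gives
$$\mu(T_\tau)=\operatorname{rk}_W(T_\tau)\qquad\text{for all }\tau\ge0.\tag{2}$$
In particular $\operatorname{rk}_W(T_0)=0$. As $1\in W$, this means that $\mu_a>0$ for all $a$.

**Step 2: the weight.** By linear programming duality there is $z\in\mathbb Q^S$ with $\log_q|\det_B|\le z(B)$ for every $W$-basis $B$, and with equality for the active ones. For a positive integer $L$, put
$$\omega_a=q^{-z_a-L\mu_a}.$$
Every active basis is $\omega$-maximal, because it also minimizes $\mu(B)$.

For each $\varepsilon$ define a second weight $\omega^{(\varepsilon)}=(\omega|f^\varepsilon|)^{1/m}$. We take $L$ so large that the following hold for every $\varepsilon$.

1. Every $\omega^{(\varepsilon)}$-maximal $U$-basis minimizes $\mu$, and is therefore greedy for $(T_\tau)$.
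2. If $g$ is a Lagrange function of a $U$-basis, then $f^\varepsilon g^m$ peaks, with respect to $\omega$, only at points where $\mu$ takes its least value on the support of $g$.

This is possible because only finitely many bases and functions are involved.

**Step 3: the peaks meet every active basis in many points.** Fix $\varepsilon$ and an $\omega^{(\varepsilon)}$-maximal $U$-basis $B'$, with Lagrange functions $g_c$. Put $v_c=f^\varepsilon g_c^m\in W$. By Lemma 2.7, $v_c$ peaks at $c$ with respect to $\omega$. It vanishes on $B'\setminus\{c\}$.

Fix $\tau$. By property 2, if $c\in B'\cap T_\tau$ then all the peaks of $v_c$ lie in $E_\varepsilon\cap T_\tau$. We claim that every active $B$ satisfies
$$|B\cap E_\varepsilon\cap T_\tau|\ge|B'\cap T_\tau|.\tag{3}$$

Suppose not. Then some non-trivial combination $v=\sum_{c\in B'\cap T_\tau}\lambda_cv_c$ vanishes on $B\cap E_\varepsilon\cap T_\tau$. Since $v(c)=\lambda_cv_c(c)$, we have
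$$\|v\|=\max_c\|\lambda_cv_c\|>0.$$
At a point $a\notin E_\varepsilon\cap T_\tau$ none of these $v_c$ peaks, so $\omega_a|v(a)|<\|v\|$. Thus $v$ peaks at no point of $B$. This contradicts Lemma 2.7 and proves (3).

**Step 4: summation.** Average (3) with the coefficients $p_B$. Using property 1, the hypothesis on ranks, and (2), we obtain
$$\mu(E_\varepsilon\cap T_\tau)\ge\operatorname{rk}_U(T_\tau)\ge\frac{\operatorname{rk}_W(T_\tau)}R=\frac{\mu(T_\tau)}R.$$
For every $E\subset S$,
$$\int_0^\infty\mu(E\cap T_\tau)\,\frac{d\tau}{\tau^2}=\sum_{a\in E}\mu_a\int_{\mu_a}^\infty\frac{d\tau}{\tau^2}=|E|.$$
Integrating the previous inequality against $d\tau/\tau^2$ therefore gives $|E_\varepsilon|\ge|S|/R$. ∎

### 3.3. Proof of Theorem 1

Suppose first that $K$ is non-archimedean. Let $m$ be the exponent of the group $G=K^*/\Lambda$, and write $G$ as a product of $\kappa$ cyclic groups. Choose $e\ge1$ with $1+\pi^e\mathcal O\subset\Lambda$. Let $\Theta$ and $r$ be as in Lemma 2.8, and put $R=(2m)^k$.

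**Proposition 3.3.** *Let $Y\subset\overline K{}^k$ be irreducible and $S\subset Y(K)$ finite. Let $f_1,\dots,f_s$ be polynomials over $K$ whose degrees sum to at most $D$. Suppose that they have no zeros on $S$, and that different points of $S$ realize different $\Lambda$-sign conditions. Then*
$$|S|\le(2R)^{\kappa+1}\deg(Y)\,\bigl(2mr(q+1)D\bigr)^{\dim Y}.$$

*Proof.* We may assume $S\ne\emptyset$. Let $U$ and $W$ be given by the polynomials of degree at most $D$ and $2mD$, respectively. By Lemma 2.2, the hypotheses of Proposition 3.2 hold. Let $\omega$ be the weight that it provides.

Identify $\{0,\dots,m-1\}^s$ with the group $\Gamma=(\mathbb Z/m)^s$, and put
$$A_a=\{\varepsilon\in\Gamma:a\in E_\varepsilon\}.$$
The mean of $|A_a|/|\Gamma|$ over $a\in S$ is at least $1/R$. Call $a$ *good* if $|A_a|\ge|\Gamma|/(2R)$. Then at least $|S|/(2R)$ points are good.

For good $a$ and $\varepsilon\in A_a$, choose a polynomial $f^\varepsilon g^m$ with $\deg g\le D$ that peaks at $a$. Divide it by its value at $a$, and call the result $v_{a,\varepsilon}$. For $\varepsilon,\varepsilon'\in A_a$ put
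$$\theta_{a,\varepsilon,\varepsilon'}=\Theta(v_{a,\varepsilon},v_{a,\varepsilon'}).$$
This polynomial has degree at most $2mrD$. By Lemma 2.8, for every $b\in S$,
$$\omega_b^r\,|\theta_{a,\varepsilon,\varepsilon'}(b)|\le\Bigl(\omega_b\max\bigl(|v_{a,\varepsilon}(b)|,|v_{a,\varepsilon'}(b)|\bigr)\Bigr)^r\le\omega_a^r,$$
with equality throughout when $b=a$. So $\theta_{a,\varepsilon,\varepsilon'}$ peaks at $a$ with respect to the weight $\omega^r$. If it also peaks at $b$, then $v_{a,\varepsilon}(b)$ and $v_{a,\varepsilon'}(b)$ are non-zero, and
$$v_{a,\varepsilon}(b)/v_{a,\varepsilon'}(b)\in1+\pi^e\mathcal O\subset\Lambda.\tag{4}$$

Let $\mathcal G$ be the set of all the polynomials $\theta_{a,\varepsilon,\varepsilon'}$. Define the sets $\mathcal G(b)$ as in Lemma 2.9, using the weight $\omega^r$. For good $a$, the set $\mathcal G(a)$ is non-empty.

Fix a good $a$. We claim that at most $(2R)^\kappa$ points $b$ satisfy $\mathcal G(b)=\mathcal G(a)$. To each $b\in S$ attach the homomorphism
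$$\gamma_b\colon\Gamma\to G,\qquad\gamma_b(\varepsilon)=\bigl(f^\varepsilon(b)/f^\varepsilon(a)\bigr)\Lambda.$$
It determines the sign condition at $b$, and hence $b$ itself. All $m$-th powers in $K^*$ lie in $\Lambda$, so whenever $v_{a,\varepsilon}(b)\ne0$ its class in $G$ is $\gamma_b(\varepsilon)$.

If $\mathcal G(b)=\mathcal G(a)$, then (4) shows that $\gamma_b$ is constant on $A_a$. It therefore factors through the quotient of $\Gamma$ by the subgroup generated by $A_a-A_a$. This quotient has order at most $2R$, so it admits at most $(2R)^\kappa$ homomorphisms to $G$. This proves the claim.

The good points thus give at least $|S|/(2R)^{\kappa+1}$ distinct non-empty sets $\mathcal G(a)$. Lemma 2.9, with $t=2mrD$, completes the proof. ∎

*Proof of Theorem 1.* Let $K$ be non-archimedean. Choose one point of $V(K)$ for each realized sign condition, and assign it to a variety $Y\in\mathcal Y$ as in Lemma 2.4.

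Fix $Y$. The polynomials $P_i$ that do not vanish identically on $Y$ are non-zero at the points assigned to $Y$, and their signs distinguish these points. So Proposition 3.3 applies to them. Summing over $\mathcal Y$ gives
$$N_\Lambda(\mathcal P,V(K))\le(k+1)\bigl(2(2m)^k\bigr)^{\kappa+1}\bigl(2mr(q+1)\bigr)^k\,\delta_V(D).$$
This is at most $C^k\delta_V(D)$ with $C=4mr(q+1)(4m)^{\kappa+1}$.

If $K=\mathbb C$, then $\Lambda=\mathbb C^*$. At most one point is assigned to each $Y$, and Lemma 2.4 gives the bound with $C=2$.

If $K=\mathbb R$, it suffices to treat $\Lambda=\mathbb R_{>0}$. Chardin [6] proved that an irreducible variety $Y$ of dimension $j$ satisfies
$$H_Y(D)\le\deg(Y)\binom{D+j}{j},$$
and the binomial coefficient is at most $(2D)^j$. Hence $H_{V(\mathbb R)}(D)\le2^k\delta_V(D)$. Theorem 3(a) now gives the bound with $C=24$. ∎

### 3.4. Proofs of the corollaries

*Proof of Corollary 2.* If $\deg Q\le t$, Bezout's inequality gives $\delta_{V\cap\{Q=0\}}(t)\le\delta_V(t)$. Put $d_{\ell+1}=D$ and $V_0=\overline K{}^k$. For $1\le i\le\ell$,
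$$\delta_{V_i}(d_{i+1})\le(d_{i+1}/d_i)^{k_i}\,\delta_{V_i}(d_i)\le(d_{i+1}/d_i)^{k_i}\,\delta_{V_{i-1}}(d_i).$$
Since $\delta_{V_0}(d_1)=d_1^k$, these inequalities give
$$\delta_{V_\ell}(D)\le D^{k_\ell}\prod_{i=1}^\ell d_i^{\,k_{i-1}-k_i}.$$
Now apply Theorem 1. ∎

*Proof of Corollary 4.* (a) If $n\ge1$ points are shattered, Theorem 1 gives $2^n\le(Cnsd)^k$. With $u=n/k$ this reads $u\le\log_2(Cksd)+\log_2u$. Since $\log_2u\le1+u/2$, we get $u\le2\log_2(2Cksd)$.

(b) By Macintyre's theorem [13], extended to finite extensions of $\mathbb Q_p$ in [16], the set $A$ is a Boolean combination of finitely many sets of the form $\{y:g_j(y)\text{ is an }n_j\text{-th power}\}$, where the $g_j$ are polynomials. Let $n=\prod_jn_j$. The group $\Lambda$ of $n$-th powers in $K^*$ is open and has finite index [12, Chapter II]. The $\Lambda$-signs at $x$ of the polynomials $g_j\circ F_i$ determine the set $\{i:F_i(x)\in A\}$. Their degrees sum to at most $sd\sum_j\deg g_j$, so Theorem 1 gives the result. ∎
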